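\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\def\RR{\mathbb{R}}
\def\ii{\mathbf{i}}
\def\kk{\mathbf{k}}
\def\mm{\mathbf{m}}
\def\NN{\mathbf{N}}
\def\cB{\mathcal{B}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cO{\mathcal{O}}
\def\HR{\mathrm{HR}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[Log-concavity of Littlewood-Richardson coefficients]{Log-concavity of Littlewood-Richardson and branching coefficients for reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
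We prove that the equivariant Littlewood-Richardson coefficients of every Coxeter group, taken with any real Cartan matrix, are dually Lorentzian polynomials in the simple roots. Their coefficients are therefore nonnegative, as Berenstein and Richmond conjectured, and also log-concave. We prove the same for the expansion of a Schubert class pulled back along any monotone map of Bruhat graphs, for instance to a reflection subgroup or along a noncrystallographic folding. As an application we settle the strong positivity conjecture of Berenstein and Richmond. It fails in type $A_6$, but it holds for all Coxeter groups once the powers $t^n$ are replaced with $\binom tn$. The proofs rest on Hodge-Riemann relations for sheaves on Bruhat graphs, which we establish without geometry.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the inequalities satisfied by the structure constants of Schubert calculus for an arbitrary Coxeter group $W$. The dual of the Kostant-Kumar nil Hecke algebra \cite{KK} has a basis of Schubert classes $\sigma_w$, $w\in W$, and the equivariant Littlewood-Richardson coefficients are the polynomials $p_{u,v}^w$ in the simple roots determined by
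\begin{equation}\label{eq:LR}
\sigma_u\sigma_v=\sum_{w\in W}p_{u,v}^w\,\sigma_w\ .
\end{equation}
If $W$ is the Weyl group of a Kac-Moody group $G$, then \eqref{eq:LR} is the multiplication table of $H_T^*(G/B)$, and geometry shows that $p_{u,v}^w$ has nonnegative coefficients \cite{Gr,KN}.

Following work of Duan \cite{Du} and Willems \cite{Wil}, Berenstein and Richmond \cite{BR} gave a formula for $p_{u,v}^w$ in terms of the Cartan matrix $(a_{ij})$, valid for all Coxeter groups (see also the survey \cite{RZ}). Its summands are nonnegative when $a_{ij}a_{ji}\ge4$ for all $i\ne j$, that is, when $W$ has no braid relations. They conjectured that the sum is always nonnegative, and made a stronger conjecture about a deformation of the Cartan matrix. Nonnegative formulas for the ordinary structure constants in type $A$ have recently been found by Spink and Tewari \cite{ST} and by Lam \cite{La}. In another direction, several polynomials of Schubert calculus have been shown to be Lorentzian or dually Lorentzian \cite{ATZ,CLM,HMMS}. These log-concavity results use algebraic varieties, which a general Coxeter group does not have.

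We remove the hypothesis $a_{ij}a_{ji}\ge4$ from the positivity theorem of \cite{BR} and strengthen its conclusion: $p_{u,v}^w$ is always dually Lorentzian (Theorem \ref{th:LR}). Multiplication is pullback along the diagonal $W\to W\times W$, and our main result (Theorem \ref{th:main}) treats pullback along every monotone map of Bruhat graphs. Such a map is not required to come from a map of varieties, even when both groups are Weyl groups. This generality allows us to decide the stronger conjecture as well (Theorem \ref{th:t}).

\begin{remark}
We use the sheaves of Braden and MacPherson \cite{BM}, built for the opposite Bruhat order, and translation functors of the kind studied by Fiebig \cite{Fi}. Hodge-Riemann relations were brought to general Coxeter groups by Elias and Williamson \cite{EW}. Our Theorem \ref{th:local} is the opposite-order counterpart of their theorem and of Williamson's local Hodge theory \cite{Wi}. It is proved here by a different induction, on the point at which the stalk is taken. See \cite{GGZZ} for another Hodge theory of Bruhat intervals. Obtaining positivity from a deformation along which a form cannot degenerate is an idea of Bloch and Gieseker \cite{BG}; see \cite{LS} for positivity of Schur classes in an abstract setting.
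\end{remark}

\begin{remark}
Our argument is a deformation argument. It does not cancel the negative summands in the formula of \cite{BR}, and we do not obtain a subtraction-free rule for $p_{u,v}^w$.
\end{remark}

\section{Definitions and main results}\label{sect:results}

\begin{definition}
Let $I$ be a finite set. A {\it real Cartan matrix} is a real $I\times I$ matrix $A=(a_{ij})$ with $a_{ii}=2$ such that, for $i\ne j$:
\begin{itemize}
\item $a_{ij}\le0$, and $a_{ij}=0$ if and only if $a_{ji}=0$;
\item either $a_{ij}a_{ji}\ge4$, and then we put $n_{ij}=\infty$, or $a_{ij}a_{ji}=4\cos^2(\pi/n_{ij})$ for an integer $n_{ij}\ge2$, with $a_{ij}=a_{ji}$ if $n_{ij}$ is odd.
\end{itemize}
\end{definition}

This is the setting of the conjectures in \cite[Section 2]{BR}. The Coxeter group $W$ with exponents $n_{ij}$ acts faithfully on $V=\bigoplus_i\RR\alpha_i$ by $s_i\alpha_j=\alpha_j-a_{ij}\alpha_i$. Put $S=\RR[\alpha_i,i\in I]$, with $\deg\alpha_i=1$. We write $R(y)$ for the set of reduced words of $y$, $\le$ for the Bruhat order, and $[m]=\{1,\ldots,m\}$.

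We recall some standard facts \cite{Vi}, \cite[Chapters 2, 4]{BB}. Every root is positive or negative. Every reflection $s_\beta$ has a positive root $\beta$, whose scaling will not matter, and distinct reflections have nonproportional roots. The {\it Bruhat graph} has an edge $y\to s_\beta y$ with {\it label} $\beta$ whenever $s_\beta y<y$, or equivalently $y^{-1}\beta$ is negative. For a word $\ii=(i_1,\ldots,i_m)$ put $\beta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$. If $\ii\in R(y)$, the edges leaving $y$ are obtained by deleting one letter, and their labels are $\beta_1,\ldots,\beta_m$.

The Schubert class $\sigma_v$ is the function $W\to S$ given by the formula of \cite{AJS,Bi}:
\begin{equation}\label{eq:billey}
\sigma_v(s_{i_1}\cdots s_{i_m})=\sum_{L\subset[m]:\ \ii_L\in R(v)}\ \prod_{k\in L}\beta_k\ ,
\end{equation}
where $\ii_L$ is the subword in positions $L$. The word $\ii$ need not be reduced. This is the coefficient of $x_v$ in $s_{i_1}\cdots s_{i_m}$, where $s_i=1+\alpha_ix_i$ in the nil Hecke algebra, so \eqref{eq:LR} defines the coefficients of \cite{BR,KK}. For a function $f$ on $[e,w]$ and $\ii\in R(w)$ put
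$$\int_wf=(\partial_{i_1}\cdots\partial_{i_m}f)(e),\qquad(\partial_if)(y)=\frac{f(ys_i)-f(y)}{y\alpha_i}\ .$$
Then $\int_w\sigma_v=\delta_{v,w}$. Thus $\int_wf$ is the coefficient of $\sigma_w$ in $f$, and $p_{u,v}^w=\int_w\sigma_u\sigma_v$.

\begin{definition}
A homogeneous polynomial of degree $d$ with nonnegative coefficients is {\it Lorentzian} if $d\le1$, or if every quadratic form obtained by differentiating it along $d-2$ vectors with positive entries has at most one positive eigenvalue. A homogeneous polynomial $\sum c_\kk\zeta^\kk$ is {\it dually Lorentzian} \cite{RSW} if $\sum_{\kk\le\NN}c_\kk Y^{\NN-\kk}/(\NN-\kk)!$ is Lorentzian for every $\NN=(N,\ldots,N)$. Zero is allowed in both cases.
\end{definition}

This is equivalent to the definition of Br\"and\'en and Huh; see \cite[Theorem 2.30]{BH} and \cite{BL}. Nonnegative linear substitutions preserve Lorentzian polynomials \cite[Theorem 2.10]{BH}. By \cite[Theorem 2.25, Proposition 4.4]{BH}, the support of a nonzero dually Lorentzian polynomial is the set of all lattice points of a generalized permutohedron, and
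\begin{equation}\label{eq:logconcave}
c_\kk\ge0,\qquad c_\kk^2\ge c_{\kk+\mathbf e_i-\mathbf e_j}\,c_{\kk-\mathbf e_i+\mathbf e_j}\ .
\end{equation}

\begin{theorem}\label{th:LR}
Let $A$ be any real Cartan matrix and let $u,v,w\in W$. Then:

(a) $p_{u,v}^w$ is dually Lorentzian in the simple roots. In particular, its coefficients satisfy \eqref{eq:logconcave} and its Newton polytope is saturated.

(b) If $s_iv<v\le w$, then $p_{u,v}^w\ge\alpha_i\,p_{u,s_iv}^w$ for all positive values of the simple roots.
\end{theorem}

\begin{remark}
By (b), if $v=v_1v_2\le w$ with $\ell(v)=\ell(v_1)+\ell(v_2)$ and $p_{u,v_2}^w\ne0$, then $p_{u,v}^w\ne0$. This gives, for all Coxeter groups, the inclusion left open in the nonvanishing conjecture of \cite{CFXY}. See \cite[Appendix B]{Ze} for a geometric treatment in type $A$.
\end{remark}

Theorem \ref{th:LR} is the diagonal case of a statement about maps between two Coxeter groups. Let $U$ be a real vector space with basis $\zeta_1,\ldots,\zeta_n$. We call a linear map $V\to U$ {\it positive} if it sends each simple root to a nonzero nonnegative combination of the $\zeta_j$.

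\begin{definition}
Let $(I',W',V')$ come from a second real Cartan matrix, and let $w\in W'$. A {\it monotone map} is a map $\phi:[e,w]\to W$, together with positive maps $\psi:V\to U$ and $\psi':V'\to U$, such that:
\begin{itemize}
\item[(M1)] the labels of two distinct edges of $[e,w]$ with a common vertex have nonproportional images under $\psi'$;
\item[(M2)] for each edge $y\to z$ of $[e,w]$, with label $\beta'$, there is a directed path (possibly empty) from $\phi(y)$ to $\phi(z)$ all of whose labels $\beta$ satisfy $\psi(\beta)\in\RR\psi'(\beta')$.
\end{itemize}
We put $\phi^*\sigma_v=\psi\circ\sigma_v\circ\phi$ and $\omega_i=\psi'\circ\sigma_{s_i}$ for $i\in I'$. In $\int_w$ the roots of $W'$ are replaced with their images under $\psi'$.
\end{definition}

\begin{example}\label{ex:maps}
(a) {\it Products.} The inclusion $[e,w]\to W'$ is monotone, with $\psi=\psi'$. Two monotone maps with the same $\psi'$ combine to a monotone map into $W_1\times W_2$. Hence a product of pullbacks of Schubert classes is again such a pullback.

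(b) {\it Reflection subgroups.} Let $\phi:W'\to W$ be a homomorphism and $\psi':V'\to V$ a positive equivariant map such that each $\phi(s_i)$ is a reflection with root $\psi'(\alpha_i)$. Take $U=V$ and $\psi=Id$. The roots $y^{-1}\beta'$ and $\phi(y)^{-1}\psi'(\beta')$ have the same sign, which gives (M2). A reflection is determined by these signs as $y$ varies, which gives (M1). For symmetric $A$ this covers all finitely generated reflection subgroups \cite{Dy}.

(c) {\it Foldings.} Let $I=\bigsqcup_{i\in I'}I_i$, where each $I_i$ consists of pairwise commuting nodes. Suppose that $\phi(s_i)=\prod_{j\in I_i}s_j$ defines a homomorphism, and that $\psi:V\to V'$ is equivariant with $\psi(\alpha_j)\in\RR_{>0}\alpha_i$ for $j\in I_i$. Take $U=V'$ and $\psi'=Id$. Deleting a letter in $W'$ amounts to deleting a block of commuting letters in $W$, one at a time, so $\phi$ is monotone. An example is Lusztig's embedding of $H_4$ in $E_8$.
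\end{example}

Pullbacks along foldings were constructed in \cite{LZ}. Positivity of pullbacks along the pattern maps of flag varieties was proved in \cite{AS}. We can now state the main result.

\begin{theorem}\label{th:main}
Let $\phi:[e,w]\to W$ be a monotone map and let $v\in W$. Then:

(a) For each multi-index $\mm$, the integral $\int_w\omega^\mm\,\phi^*\sigma_v$ is a polynomial $\sum_\kk c(\mm,\kk)\zeta^\kk$, and
\begin{equation}\label{eq:GN}
G_N(X,Y)=\sum_{\mm}\sum_{\kk\le\NN}c(\mm,\kk)\,\frac{X^\mm}{\mm!}\,\frac{Y^{\NN-\kk}}{(\NN-\kk)!}
\end{equation}
is Lorentzian for every $N\ge0$. In particular, the branching coefficient $\int_w\phi^*\sigma_v$ is dually Lorentzian.

(b) If $s_iv<v\le\phi(w)$, then $\int_w\phi^*\sigma_v\ge\psi(\alpha_i)\int_w\phi^*\sigma_{s_iv}$ for all positive values of $\zeta_1,\ldots,\zeta_n$.
\end{theorem}

Theorems \ref{th:LR} and \ref{th:main} are proved in Section \ref{sect:lorentzian}.

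We turn to the strong positivity conjecture. Put $A(t)=(1+t)A-2t\cdot Id$. For $\ii\in R(w)$, the Bott-Samelson algebra of $A(t)$ is the commutative $S[t]$-algebra with generators $\tau_1,\ldots,\tau_m$ and relations
\begin{equation}\label{eq:BS}
\tau_k^2=\Big(\alpha_{i_k}-\sum_{l<k}A(t)_{i_l,i_k}\tau_l\Big)\tau_k\ .
\end{equation}
The monomials $\tau_L=\prod_{k\in L}\tau_k$ form a basis. Put $\tau_u=\sum_{\ii_L\in R(u)}\tau_L$. The Littlewood-Richardson polynomial $p_{u,v}^\ii(t)$ of \cite{BR} is the coefficient of $\tau_{[m]}$ in $\tau_u\tau_v$. It satisfies $p_{u,v}^\ii(0)=p_{u,v}^w$, and it is conjectured in \cite[Section 2]{BR} that all its coefficients are nonnegative.

\begin{theorem}\label{th:t}
(a) For every real Cartan matrix, all $u,v,w\in W$ and all $\ii\in R(w)$,
$$p_{u,v}^\ii(t)\in\sum_{n\ge0}\RR_{\ge0}[\alpha_i,i\in I]\cdot\binom tn\ .$$

(b) One cannot replace $\binom tn$ with $t^n$. In type $A_6$ there are $u,v,\ii$ with $p_{u,v}^\ii(t)=-2t+O(t^2)$.
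\end{theorem}

Part (a) is proved in Section \ref{sect:t} and part (b) in Section \ref{sect:examples}.

\begin{remark}
Exchanging two adjacent commuting letters of $\ii$ only exchanges two generators in \eqref{eq:BS}, and it preserves each $\tau_u$. So $p_{u,v}^\ii(t)$ depends only on the commutativity class of $\ii$, as was also conjectured in \cite{BR}.
\end{remark}

\section{Hodge-Riemann relations for filtered spaces}\label{sect:linear}

A {\it filtered space} is a finite-dimensional real vector space $H$ with a symmetric bilinear form and an increasing filtration $F_jH$, where $F_jH=0$ for $j<0$ and $F_jH=H$ for large $j$. Put $P_jH=F_jH\cap(F_{j-1}H)^\perp$.

\begin{definition}
We say that $H$ satisfies $\HR_j$ if $(-1)^j\la h,h\ra>0$ for all nonzero $h\in P_jH$. We say that $H$ is {\it Hodge} if it satisfies $\HR_j$ for all $j$.
\end{definition}

The radicals of $F_{j-1}H$ and $F_jH$ lie in $P_jH$. So $\HR_j$ says that these two spaces are nondegenerate and that their signatures differ by $(-1)^j\dim F_jH/F_{j-1}H$. In particular, it is an open condition on the form and the filtration. An orthogonal direct sum of filtered spaces satisfies $\HR_j$ if and only if each summand does. We write $H\la k\ra$ for $H$ with the filtration $F_{j-k}H$ and with the form multiplied by $(-1)^k$.

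The next lemma is used in both of our inductions. The decomposition in it is not assumed to split the filtration.

\begin{lemma}\label{le:split}
Let a filtered space $H$ be the orthogonal direct sum of subspaces $B$ and $K$. Let $F_jB$ be the projection of $F_jH$ to $B$, and let $F_jK=K\cap F_jH$. Assume that
\begin{equation}\label{eq:degree one}
F_{j-1}B\subset F_jH\quad\text{for all }j\ .
\end{equation}

(a) If $H$ satisfies $\HR_j$, then $F_jK$ is nondegenerate.

(b) If $H$ satisfies $\HR_j$ and $(-1)^{j+1}\la c,c\ra\ge0$ for all $c\in P_{j+1}K$, then $B$ satisfies $\HR_j$.

(c) If $H$ and $B$ are Hodge, then so is $K$.
\end{lemma}

\begin{proof}
By \eqref{eq:degree one}, the projection to $K$ maps $F_jH$ into $F_{j+1}K$.

(a) An element of the radical of $F_jK$ is therefore an isotropic element of $P_jH$. Hence it is zero.

(b) Let $0\ne b\in P_jB$ and choose $c\in K$ with $b+c\in F_jH$. By (a) we may change $c$ by an element of $F_jK$ so that $c\in P_{j+1}K$. Then $b+c\in P_jH$, and
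$$(-1)^j\la b,b\ra=(-1)^j\la b+c,b+c\ra+(-1)^{j+1}\la c,c\ra>0\ .$$

(c) Let $0\ne c\in P_jK$. The functional $\la c,\cdot\ra$ on $F_{j-1}H$ factors through the nondegenerate space $F_{j-1}B$. So there is $b\in F_{j-1}B$ such that $b+c$ is orthogonal to $F_{j-1}H$. By \eqref{eq:degree one} we have $b+c\in P_jH$ and $b\in P_{j-1}B$. Hence
$$(-1)^j\la c,c\ra=(-1)^j\la b+c,b+c\ra+(-1)^{j-1}\la b,b\ra>0\ .\qedhere$$
\end{proof}

\begin{lemma}\label{le:limit}
Let $H=B\oplus K$, with the filtrations on $B$ and $K$ defined as above, and let $B$ and $K$ be Hodge. Then $H$ is Hodge for the form $c_1\la\,,\ra_B+c_2\la\,,\ra_K$ whenever $c_1,c_2>0$ and $c_1/c_2$ is large. The bound is uniform on compact families of Hodge forms on $B$ and $K$.
\end{lemma}

\begin{proof}
Rescale $B$ by $\sqrt{c_1}$ and $K$ by $\sqrt{c_2}$. The form becomes constant, and $F_jH$ tends to $F_jB\oplus F_jK$ as $c_1/c_2\to\infty$. The limit is Hodge, and this is an open condition.
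\end{proof}

\section{Sheaves on the Bruhat graph and local Hodge-Riemann relations}\label{sect:local}

\subsection{Sheaves}
A {\it sheaf} $\cF$ consists of free $S$-modules $\cF_y$ of finite rank, $y\in W$, graded in nonnegative degrees, and of a graded $S$-linear map $\rho:\cF_y\to\cF_z/\beta\cF_z$ for each edge $y\to z$ with label $\beta$. Morphisms are homogeneous maps of stalks commuting with the $\rho$. A {\it section} over a subset of $W$ is a family $(f_y)$ with $\rho(f_y)=f_z\bmod\beta$ along its edges. We call $\cF$ {\it generated} if each element of each stalk extends to a global section.

The sheaf $\cO$ has all stalks $S$, with the quotient maps $\rho$. The functions $y\mapsto y\lambda$ for $\lambda\in V$ are sections of $\cO$. By \eqref{eq:billey}, so are the $\sigma_v$.

\begin{lemma}\label{le:edge}
Let $\cF$ be generated, let $y\to z$ be an edge with label $\beta$, and let $\Gamma$ be the module of sections over $\{y,z\}$. Then there is an exact sequence
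\begin{equation}\label{eq:edge}
0\to\beta\cF_z\to\Gamma\to\cF_y\to0\ ,
\end{equation}
and every element of $\Gamma$ extends to a global section. If a linear form $\gamma$ is not proportional to $\beta$, then $\Gamma/\gamma\Gamma$ embeds in $(\cF_y\oplus\cF_z)/\gamma(\cF_y\oplus\cF_z)$.
\end{lemma}

\begin{proof}
The sequence is clear, and it reduces the second claim to elements of $\beta\cF_z$. For these, extend an element of $\cF_z$ and multiply by the section $g\mapsto gz^{-1}\beta+\beta$ of $\cO$, which equals $2\beta$ at $z$ and $0$ at $y$. Finally, $\gamma$ is a nonzerodivisor on $(\cF_y\oplus\cF_z)/\Gamma=\cF_z/\beta\cF_z$.
\end{proof}

Let $\rho_y:\cF_y\to\bigoplus_{y\to z}\cF_z/\beta\cF_z$ be the sum of the edge maps. Denote its kernel by $\cF_y^!$, and denote by $\cF_{\partial y}$ the image in its target of the sections over $\{z:z<y\}$. We call $\cF$ {\it pure} if $\rho_y(\cF_y)=\cF_{\partial y}$ for all $y$. By adding one vertex at a time, one sees that $\cF$ is pure if and only if it is generated and every section over a lower set extends to $W$.

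The Braden-MacPherson sheaf $\cB^v$ is the pure sheaf defined as follows. Put $\cB^v_y=0$ for $y\not\ge v$ and $\cB^v_v=S$. For $y>v$ let $\rho_y:\cB^v_y\to\cB^v_{\partial y}$ be a minimal graded free cover. If $S_+$ is the ideal generated by $V$, minimality means that
\begin{equation}\label{eq:minimal}
(\cB^v_y)^!\subset S_+\cB^v_y\quad\text{for }y\ne v\ .
\end{equation}
Any graded free cover is the sum of a minimal one and a zero map. By induction on the length of the vertex, every pure sheaf is therefore isomorphic to $\bigoplus_zN_z\otimes\cB^z$ for some graded real vector spaces $N_z$.

Put $e_y=\sigma_y(y)$, the product of the labels of the edges leaving $y$. At a minimal point $y$ of its support, a section of $\cO$ over a lower set is divisible by $e_y$. So it is an $S$-linear combination of Schubert classes. Hence $\cO$ is pure, and $\cO=\cB^e$.

A {\it form of degree $d$} on $\cF$ is a family of symmetric $S$-bilinear forms $\la\,,\ra_y:\cF_y\times\cF_y\to S$ such that $\deg\la a,b\ra_y=\deg a+\deg b+d$ and $\la a,b\ra_y\equiv\la\rho a,\rho b\ra_z\bmod\beta$ along the edges. Then $e_y$ divides $\la\cF_y^!,\cF_y\ra_y$. We call $\cF$ {\it self-dual at $y$} if $e_y^{-1}\la\,,\ra_y$ identifies $\cF_y^!$ with the $S$-dual of $\cF_y$.

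The sheaf $\cB^v$ has a form of degree $\ell(v)$ with $\la1,1\ra_v=e_v$. To define it at $y>v$, extend the elements of a homogeneous basis of $\cB^v_y$ to sections. Their pairings are sections of $\cO$ over $\{z:z<y\}$, and we extend these to $y$. We fix such a form for each $v$.

By \eqref{eq:minimal}, a section of $\cB^v$ of degree zero is determined by its value at $v$. Let $\mathbf 1$ be the one with value $1$. It spans the degree zero part of every stalk, and
\begin{equation}\label{eq:11}
\la\mathbf 1,\mathbf 1\ra=\sigma_v\ .
\end{equation}
Indeed, the difference is a section of $\cO$ of degree $\ell(v)$ supported on $\{y:y>v\}$, where $\deg e_y>\ell(v)$.

\subsection{Left translation}
Fix a simple reflection $r$ with simple root $\alpha$. Let $\cF$ be a pure sheaf with a form of degree $d$. We define its {\it translate} $\cG$. The stalk $\cG_y$ is the set of sections $(a,b)\in\cF_y\oplus\cF_{ry}$ over $\{y,ry\}$, with
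$$p\cdot(a,b)=(pa,r(p)b),\qquad\la(a,b),(a',b')\ra_y=\frac{\la a,a'\ra_y-r\la b,b'\ra_{ry}}{\alpha}\ .$$
It is free by \eqref{eq:edge}. The {\it swap} $(a,b)\mapsto(b,a)$ is an $r$-semilinear isometry $\cG_y\to\cG_{ry}$. On an edge $y\to ry$ we let $\rho$ be the swap modulo $\alpha$.

Any other edge $y\to z$, with label $\beta$, is accompanied by an edge $ry\to rz$ with label $r\beta$, and we apply the edge maps of $\cF$ to the two components. By Lemma \ref{le:edge}, this gives a map to $\cG_z/\beta\cG_z$. Each global section $f$ of $\cF$ gives a section $\tilde f_y=(f_y,f_{ry})$ of $\cG$. So $\cG$ is a generated sheaf with a form of degree $d-1$.

\begin{lemma}\label{le:translate}
The sheaf $\cG$ is pure. The map $\pi(a,b)=a$ is a morphism $\cG\to\cF$ which is surjective on stalks. The map $\kappa(a)=(\alpha a,0)$ is a morphism $\cF\to\cG$ of degree one.
\end{lemma}

\begin{proof}
The claim about $\pi$ is clear. For $\kappa$, only an edge $y\to ry$ needs checking. If $(a,b)\in\cG_y$, then $(\alpha b,0)-(0,\alpha a)=\alpha\cdot(b,a)$ in $\cG_{ry}$, as required.

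Let $\Omega$ be a lower set with $r\Omega=\Omega$. The swap is an involution on the sections of $\cG$ over $\Omega$. An invariant section is $\tilde f$ for a section $f$ of $\cF$ over $\Omega$. An anti-invariant section is divisible by $\alpha$ in each stalk, because of the edges $y\to ry$. The quotient is an invariant section, since the other labels are prime to $\alpha$. As $\cF$ is pure, all sections of $\cG$ over $\Omega$ extend to $W$.

Now list the cosets $\{ry<y\}$ by increasing length. Let $\Omega$ be the union of those preceding $\{ry<y\}$, and assume that the purity condition holds at the vertices of $\Omega$. A section over $\{z:z<ry\}$ extends to $\Omega$, hence to $W$. So the condition holds at $ry$. A section over $\{z:z<y\}$ then extends to $\Omega\cup\{ry\}$. After subtracting a global section we may assume that it vanishes on $\Omega$, and then the swap of its value at $ry$ extends it to $y$.
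\end{proof}

\subsection{The local theorem}
For a graded free $S$-module $M$ and $x\in V^*$, let $M(x)$ be the fiber of $M$ at $x$. Let $F_jM(x)$ be spanned by the images of the elements of degree at most $j$. Let $C_y\subset V^*$ be the open cone on which the labels of all edges leaving $y$ are positive. If $ry<y$ and $x\in C_y$, then $\alpha(x)>0$ and $rx\in C_{ry}$.

\begin{theorem}\label{th:local}
For all $v,y\in W$:

(a) If $y\ne v$, then $\cB^v_y$ is generated in degrees less than $\frac12(\ell(y)-\ell(v))$.

(b) $\cB^v$ is self-dual at $y$.

(c) $\cB^v_y(x)$ is Hodge for all $x\in C_y$.

(d) Let $rv<v$ and let $\cG=\bigoplus_zN_z\otimes\cB^z$ be the translate of $\cB^v$. Then $N_z$ is concentrated in degree $k_z=\frac12(\ell(z)-\ell(v)+1)$, and the sum is orthogonal. The form on $N_z\otimes\cB^z$ is the product of the form of $\cB^z$ with a definite form on $N_z$ of sign $(-1)^{k_z}$.
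\end{theorem}

\begin{proof}
In the setting of (d), suppose that $N_z$ is concentrated in degree $k_z$. Then $e_z^{-1}\la a\otimes1,b\otimes1\ra_z$ is a real form on $N_z$. Call $z$ {\it good} if, in addition, this form is definite of sign $(-1)^{k_z}$. We shall use the following observation.

\smallskip
$(*)$ {\it Consider a sum of summands $N_z\otimes\cB^z$ with $N_z$ in degree $k_z$. On a lower set where (a) holds for these summands, its form is the orthogonal sum of the product forms.}
\smallskip

Indeed, let $y$ be a minimal vertex at which the two forms differ. Their difference at $y$ is divisible by $e_y$. By (a), its value on two generators has degree less than $\ell(y)$ unless both generators lie in $N_y$, and there it vanishes by definition.

We prove by induction on $\ell(y)$ that (a), (b), (c) hold at $y$ for all $v$, and that $y$ and $ry$ are good whenever $ry<y$ and $rv<v$. Then (d) follows from $(*)$. The case $y=e$ is trivial. Fix $r$ with $y'=ry<y$.

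In Steps 1--4 we assume $rv<v$, and we put $\cF=\cB^v$ and $k=k_{y'}=\frac12(\ell(y)-\ell(v))$. By the definition of the edge maps,
\begin{equation}\label{eq:swap}
\cG_y^!=\alpha\cdot\mathrm{swap}(\cG_{y'}^!),\qquad e_y=\alpha\cdot r(e_{y'})\ .
\end{equation}
In particular $N_y=0$, so $y$ is good. If $v\not\le y$, then $\cG_y=\cG_{y'}=0$. If $v=y$, then (a), (b), (c) are clear, $\cG$ vanishes below $y'$, and $\cG_{y'}$ is spanned by $(0,1)$, whose square is $e_{y'}$. Thus $N_{rv}=\RR$ and $rv$ is good. So let $v<y$. Note that $v\ne y'$, because $ry'>y'$.

\smallskip
{\it Step 1: two exact sequences.} Put $M=\cF_y$, $M^!=\cF^!_y$, and $\cG'=\bigoplus_{z<y'}N_z\otimes\cB^z$. Then
$$\cG_{y'}=\cG'_{y'}\oplus(N_{y'}\otimes S),\qquad\cG^!_{y'}=(\cG'_{y'})^!\oplus(N_{y'}\otimes S)\ .$$
All $z<y'$ are good by induction. By $(*)$ and induction, $\cG'$ is self-dual at $y'$, its stalk there is generated in degrees less than $k$, and its fibers over $C_{y'}$ are Hodge.

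Up to twisting the action on $M$ by $r$, there are exact sequences
\begin{equation}\label{eq:two}
0\to\alpha\cF_{y'}\to\cG_{y'}\to M\to0,\qquad0\to M^!\to\cG^!_{y'}\to\cF^!_{y'}\to0\ .
\end{equation}
The last map is onto because an element of $\cF^!_{y'}$, extended by zero, is a section over $\{z:z<y\}$, and $\cF$ is pure. The modules $\cG^!_{y'}$ and $\cF^!_{y'}$ are free, so $M^!$ is free. Since $2k$ is an integer, (a) and (b) at $y'$ show that $\alpha\cF_{y'}$ is generated in degrees at most $k$, and that $\cF^!_{y'}$ vanishes in degrees less than $k$.

\smallskip
{\it Step 2: self-duality.} Write $[\,\cdot\,]\in\mathbb Z[q^{\pm1}]$ for the graded rank. By \eqref{eq:two},
$$[M]-[M^!]=\big([\cG'_{y'}]-[(\cG'_{y'})^!]\big)+\big([\cF^!_{y'}]-q[\cF_{y'}]\big)\ .$$
By self-duality at $y'$, both terms on the right change sign under $P(q)\mapsto q^{2k}P(q^{-1})$. Grade dual modules so that the dual of a generator of degree $j$ has degree $2k-j$. Then $e_y^{-1}\la\,,\ra_y$ induces a graded map
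\begin{equation}\label{eq:linking}
M/M^!\to(M^!)^*/M^*
\end{equation}
between modules with the same Hilbert series.

We claim that it is injective. Let $\la a,M\ra_y\subset e_yS$, and let $y\to z$ be an edge with label $\beta$. The map $\rho$ is onto because $\cF$ is generated, so $\rho(a)$ lies in the radical of $\cF_z/\beta\cF_z$. By (b) at $z$, the determinant of the form on $\cF_z$ divides a power of $e_z$, so it is prime to $\beta$. Hence $\rho(a)=0$, and $a\in M^!$.

Thus \eqref{eq:linking} is an isomorphism. By \eqref{eq:minimal}, $M$ and $(M^!)^*$ are minimal free covers of its two sides. So $M\to(M^!)^*$ is an isomorphism. This proves (b).

\smallskip
{\it Step 3: the degree bound.} Let $x\in C_y$. The filtered space $H=\cG_y(x)$ is isomorphic to $\cG_{y'}(rx)$ by the swap. Since $\alpha(x)>0$, it is the orthogonal sum of its two components $B$ and $K$. Up to positive factors in the forms, \eqref{eq:two} gives
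$$B=M(x),\qquad K=\cF_{y'}(rx)\la1\ra\ .$$
So $K$ is Hodge, and $\kappa$ gives \eqref{eq:degree one}. If $N_{y'}$ vanishes in degrees less than $j$, then $H$ satisfies $\HR_i$ for $i<j$ by Step 1, and so does $B$ by Lemma \ref{le:split}(b).

Suppose that $M^!$ has a nonzero element $h$ of degree $j\le k$, and take $j$ minimal. By \eqref{eq:two}, $N_{y'}$ vanishes in degrees less than $j$. Hence $F_{j-1}B$ is nondegenerate. By \eqref{eq:minimal}, $h(x)\in F_{j-1}B$. If $a\in M$ has degree less than $j$, then $\la h,a\ra_y$ is divisible by $e_y$ and has degree less than $\ell(y)$, so it is zero. Therefore $h(x)=0$ for all $x\in C_y$, a contradiction. So $M^!$ vanishes in degrees at most $k$, and (a) follows from (b).

\smallskip
{\it Step 4: signs.} By \eqref{eq:two}, $\cG_{y'}$ is now generated in degrees at most $k$, and $\cG^!_{y'}$ vanishes in degrees less than $k$. So $N_{y'}$ is concentrated in degree $k$. By Step 3, $H$ and $B$ satisfy $\HR_j$ for $j<k$. In view of (a), this proves (c).

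Since $B$ and $K$ are Hodge, $H$ is nondegenerate of signature $\sum_j(-1)^j\dim F_jH/F_{j-1}H$. Its graded pieces vanish above degree $k$, so it is Hodge. By $(*)$, $y'$ is good and $\cG$ is self-dual at $y'$. By \eqref{eq:swap}, $\cG$ is self-dual at $y$.

\smallskip
{\it Step 5: the remaining sheaves.} Let $u\le y$ with $ru>u$, and apply the above to $v=ru\le y$. Since $N_u=\RR$, the sheaf $\cB^u$ is a summand of $\cG$. The stalk $\cG_y$ is generated in degrees at most $k$. So for every summand, $\cB^z_y$ is generated in degrees at most $k-k_z=\frac12(\ell(y)-\ell(z)-1)$. This proves (a) at $y$ for all summands, and by $(*)$ the decomposition of $\cG_y$ is orthogonal. As $\cG$ is self-dual at $y$ with Hodge fibers, $\cB^u$ satisfies (b) and (c) at $y$. This completes the induction.
\end{proof}

\section{Bott-Samelson spaces and global Hodge-Riemann relations}\label{sect:global}

Fix a monotone map $\phi:[e,w]\to W$, a word $\ii\in R(w)$ of length $m$, and $\xi\in U^*$ with all $\zeta_j(\xi)>0$. We consider sheaves on $[e,w]$ over the ring $\RR[\zeta]$, with the labels read through $\psi'$. Lemma \ref{le:edge} holds for them with the same proof. A {\it metric} on such a sheaf $\cF$ is any family of symmetric forms on the fibers $\cF_y(\xi)$. It is {\it Hodge} if all the fibers are Hodge.

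For each edge of $[e,w]$ choose a path as in (M2). A sheaf $\cF$ on $W$ then has a pullback $\phi^*\cF$, with stalks $\RR[\zeta]\otimes_S\cF_{\phi(y)}$ and with edge maps obtained by composing along the chosen paths. Morphisms and sections pull back, so $\phi^*$ preserves generated sheaves. The point $x=\xi\circ\psi$ is positive on all positive roots. By Theorem \ref{th:local}(c), the form of $\cB^v$ gives a Hodge metric on $\phi^*\cB^v$. By (M2), this sheaf is zero unless $v\le\phi(w)$.

\subsection{Right translation}
Let $s=s_{i_m}$ and let $\cF$ be a generated sheaf on $[e,w]$. Define a sheaf $\Theta\cF$ on $[e,ws]$ by letting $(\Theta\cF)_y$ be the module of sections of $\cF$ over $\{y,ys\}$. On an edge $y\to ys$ the map $\rho$ is induced by the identity. Any other edge $y\to z$ is accompanied by an edge $ys\to zs$ with the same label, and we apply $\rho$ to both components. By (M1) and Lemma \ref{le:edge}, this is well defined. Sections of $\cF$ give sections of $\Theta\cF$, and $\Theta\cF$ is generated.

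Write $\{y,ys\}=\{y_-<y_+\}$, and let $\gamma>0$ be the value of $\psi'(y_-\alpha_{i_m})$ at $\xi$. A metric on $\cF$ and a real number $\mu_m$ define the metric
\begin{equation}\label{eq:metric}
\gamma^{-1}\big(e^{\mu_m\gamma}\la\,,\ra_{y_+}-e^{-\mu_m\gamma}\la\,,\ra_{y_-}\big)
\quad\text{on}\quad(\Theta\cF)_y(\xi)=\cF_{y_+}(\xi)\oplus\cF_{y_-}(\xi)\ .
\end{equation}
Repeating this for $i_{m-1},\ldots,i_1$ we arrive at a sheaf on $\{e\}$. Its fiber at $\xi$ is a filtered space $H(\cF,\mu)$, where $\mu=(\mu_1,\ldots,\mu_m)$. The filtration depends neither on $\mu$ nor on the metric. The construction and \eqref{eq:edge} give the following properties.
\begin{itemize}
\item[(H1)] Apart from its filtration, $H(\cF,\mu)$ is the orthogonal sum of the fibers of $\cF$ at the products of the $2^m$ subwords of $\ii$. Their forms are multiplied by scalars which do not depend on $\cF$. Morphisms act componentwise.
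\item[(H2)] A morphism of degree $k$ maps $F_j$ into $F_{j+k}$. A morphism of degree zero which is surjective on stalks maps $F_j$ onto $F_j$.
\item[(H3)] $F_0H(\cF,\mu)$ is isomorphic to the degree zero part of $\cF_w$.
\item[(H4)] A section of degree $j$ gives an element of $F_j$. For $\mu=0$, the pairing of two sections $g,g'$ is the value of $\int_w\la g,g'\ra$ at $\xi$.
\end{itemize}

The sections $1$ and $\eta:y\mapsto-\psi'(y\alpha_{i_m})$ of $\cO$ give a basis of every stalk of $\Theta\cO$. Hence
\begin{equation}\label{eq:ThetaO}
\Theta\cO=\cO\cdot1\oplus\cO\cdot\eta\ .
\end{equation}
The coefficient of $\eta$ in a section $f$ of $\cO$ is $\frac12\partial_{i_m}f$. By induction, $\int_wf$ is a polynomial.

\begin{lemma}\label{le:path}
Let $\delta>0$, and take finitely many generated sheaves on $[e,w]$, each with a compact family of Hodge metrics. There is a path $\mu:[0,1]\to\RR_{>0}^m$ such that:
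\begin{itemize}
\item $H(\cF,\mu(0))$ is Hodge for all the given sheaves and metrics;
\item $H(\cO,\mu(t))$ is Hodge for all $t$, where $\cO$ has the metric $\la1,1\ra=1$;
\item $\mu(1)\in(0,\delta)^m$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Apply Lemma \ref{le:limit} to \eqref{eq:metric}, with $B=\cF_{y_+}(\xi)$ and $K=\cF_{y_-}(\xi)\la1\ra$. We obtain $T>0$ such that $\mu_m=T$ turns all the given metrics into Hodge metrics on the sheaves $\Theta\cF$.

For $\Theta\cO$, the Gram matrix in the basis $1,\mu_m\eta$, divided by $2\mu_m$, is
\begin{equation}\label{eq:gram}
\begin{pmatrix}\theta^{-1}\sinh\theta&\cosh\theta\\ \cosh\theta&\theta\sinh\theta\end{pmatrix},\qquad\theta=\mu_m\gamma\ .
\end{equation}
It extends continuously to $\mu_m=0$. Its first entry is positive and its determinant is $-1$. So for $0\le\mu_m\le T$ it defines a compact family of Hodge metrics on the sheaf \eqref{eq:ThetaO}. Apply the inductive hypothesis to this family and to the sheaves $\Theta\cF$ with $\mu_m=T$. Let $\mu'$ be the resulting path in $\RR_{>0}^{m-1}$.

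Put $H'=H(\cO,\mu'(t))$. For $\mu_m=0$, the metric \eqref{eq:gram} produces the space $H'\oplus H'$ with filtration $F_jH'\oplus F_{j-1}H'$ and quadratic form $\la a+b,a+b\ra-\la b,b\ra$. This is isomorphic to $H'\oplus H'\la1\ra$, so it is Hodge. By compactness there is $0<\varepsilon<\min(\delta,T)$ such that $H(\cO,(\mu'(t),\varepsilon))$ is Hodge for all $t$. The required path goes straight from $(\mu'(0),T)$ to $(\mu'(0),\varepsilon)$ and then follows $(\mu'(t),\varepsilon)$.
\end{proof}

\subsection{The global theorem}
The next result takes the place of Kleiman's transversality theorem.

\begin{theorem}\label{th:global}
For every $\delta>0$ there is $\mu\in(0,\delta)^m$ such that $H(\phi^*\cB^v,\mu)$ is Hodge for all $v\in W$.
\end{theorem}

\begin{proof}
Take the path of Lemma \ref{le:path} for the sheaves $\phi^*\cB^v$ with $v\le\phi(w)$, and put $H_v(t)=H(\phi^*\cB^v,\mu(t))$. We claim that all $H_v(t)$ are Hodge. Otherwise there is a first time $t_0>0$ at which some $H_v(t_0)$ violates some $\HR_j$. Choose such a pair with $2j+\ell(v)$ minimal.

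Since $\cB^e=\cO$, we have $v\ne e$. Choose a simple reflection $r$ with $rv<v$, let $\cG$ be the translate of $\cB^v$, and put $H(t)=H(\phi^*\cG,\mu(t))$. By Theorem \ref{th:local}(d),
\begin{equation}\label{eq:decomposition}
H(t)\cong\bigoplus_zH_z(t)\la k_z\ra^{\oplus\dim N_z},\qquad2(j-k_z)+\ell(z)=2j+\ell(v)-1\ .
\end{equation}
So $H(t)$ is Hodge for $t<t_0$, and $H(t_0)$ satisfies $\HR_j$ by minimality.

On the other hand, each fiber of $\phi^*\cG$ is the orthogonal sum of its two components. By (H1) this gives an orthogonal decomposition $H(t)=B\oplus K$, with subspaces independent of $t$. By (H2) applied to $\pi$, the filtered space $B$ is $H_v(t)$ with its form divided by $\alpha(x)>0$. By (H2) applied to $\kappa$, condition \eqref{eq:degree one} holds.

Lemma \ref{le:split}(c) shows that $K$ is Hodge for $t<t_0$. By Lemma \ref{le:split}(a), $F_jK$ is still nondegenerate at $t_0$. Hence $P_{j+1}K$ varies continuously up to $t_0$, and $(-1)^{j+1}\la c,c\ra\ge0$ on it at $t_0$. By Lemma \ref{le:split}(b), $H_v(t_0)$ satisfies $\HR_j$. This contradiction proves the theorem.
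\end{proof}

\begin{corollary}\label{cor:numerical}
Let $f=\phi^*\sigma_v$. At the point $\xi$:

(a) $\int_wf\ge0$.

(b) The matrix $\big(\int_wf\omega_i\omega_j\big)_{i,j\in I'}$ has at most one positive eigenvalue.

(c) If $s_iv<v\le\phi(w)$, then $\int_wf\ge\psi(\alpha_i)\int_w\phi^*\sigma_{s_iv}$.
\end{corollary}

\begin{proof}
Take $\mu$ as in Theorem \ref{th:global}. In $H(\phi^*\cB^v,\mu)$ we have $\mathbf 1\in F_0$ and $\omega_i\mathbf 1\in F_1$, and $\dim F_0\le1$ by (H3). So $\la\mathbf 1,\mathbf 1\ra\ge0$, and the form on $F_1$ has at most one positive eigenvalue. Letting $\delta\to0$ and using (H4) and \eqref{eq:11}, we obtain (a) and (b).

For (c), take $r=s_i$ and $H=B\oplus K$ as in the last proof. All three spaces are Hodge. If $k_z=0$ and $\cG_z\ne0$, then $z=rv$, so $\dim F_0H\le1$ by \eqref{eq:decomposition}. Since $\sigma_v(\phi(w))\ne0$, we have $F_0B\ne0$. Therefore $F_0K=0$, and the form is negative definite on $F_1K$.

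Write the section $\tilde{\mathbf 1}$ of $\cG$ as $\mathbf 1+c$ with $c\in F_1K$. Then $\la\tilde{\mathbf 1},\tilde{\mathbf 1}\ra_H\le\la\mathbf 1,\mathbf 1\ra_B$. By \eqref{eq:billey}, applied to a word for $y$ beginning with $i$,
$$\la\tilde{\mathbf 1},\tilde{\mathbf 1}\ra_y=\alpha_i^{-1}\big(\sigma_v(y)-r(\sigma_v(ry))\big)=\sigma_{rv}(y)\ .$$
The form on $B$ carries the factor $\alpha_i(x)^{-1}$, so (c) follows as $\delta\to0$.
\end{proof}

\section{Proof of Theorems \ref{th:main} and \ref{th:LR}}\label{sect:lorentzian}

Theorem \ref{th:main}(b) is Corollary \ref{cor:numerical}(c), and polynomiality was noted after \eqref{eq:ThetaO}. We pass from values of polynomials to their coefficients by adding nodes to the Cartan matrices. Put $f=\phi^*\sigma_v$.

\begin{lemma}\label{le:volume}
If $d=\ell(w)-\ell(v)\ge0$, then $D(X)=\frac1{d!}\int_wf\cdot\big(\sum_iX_i\omega_i\big)^d$ is Lorentzian.
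\end{lemma}

\begin{proof}
The coefficients of $D$ have degree zero in $\zeta$, so they are real numbers. They are nonnegative by Example \ref{ex:maps}(a) and Corollary \ref{cor:numerical}(a).

Let $\lambda\in\RR_{>0}^{I'}$. Add to $I'$ a node $0$ with $a_{i0}=-\lambda_i$ and $a_{0i}=-4/\lambda_i$, and extend $\psi'$ by $\alpha_0\mapsto\varepsilon\zeta_1$, where $\varepsilon>0$. The map $y\mapsto ys_0$ from $[e,w]$ to the enlarged group preserves edges and labels, so it is monotone. Since
$$\sigma_{s_0}(ys_0)=y\alpha_0=\alpha_0+\sum_i\lambda_i\sigma_{s_i}(y)\ ,$$
the function $\varepsilon\zeta_1+\sum_i\lambda_i\omega_i$ is the pullback of a Schubert class. So Corollary \ref{cor:numerical}(b) applies to the product of $f$ with any $d-2$ functions of this kind. As $\varepsilon\to0$, the matrix in that corollary tends to the Hessian of the derivative of $D$ along the corresponding $d-2$ vectors $\lambda$.
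\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(a)]
Add to $I$ pairwise commuting nodes $a=(j,b)\in[n]\times[N]$, with simple roots $\nu_a$. If $c$ is the coefficient of $\zeta_j$ in $\psi(\alpha_i)$, let the $(a,i)$ entry of the Cartan matrix be $-c$. Let the $(i,a)$ entry be $-4/c$, or $0$ if $c=0$. Enlarge $I'$ in the same way, using $\psi'$. Add the $\nu_a$ to the basis of $U$, and extend $\psi$ and $\psi'$ by $\nu_a\mapsto\nu_a$.

For a set $L$ of new nodes put $s_L=\prod_{a\in L}s_a$, and let $T_L$ be the substitution $\zeta_j\mapsto\zeta_j+\sum_{(j,b)\in L}\nu_{(j,b)}$. Then $\psi(s_L\beta)=T_L\psi(\beta)$ for $\beta\in V$, and likewise for $\psi'$.

Put $\widehat w=s_{[n]\times[N]}\,w$. The interval $[e,\widehat w]$ consists of the elements $s_Ly$ with $y\le w$. Its edges are $s_Ly\to s_{L\setminus\{a\}}y$, with label $\nu_a$, and $s_Ly\to s_Lz$, with label $s_L\beta'$, where $y\to z$ has label $\beta'$. Hence $\widehat\phi(s_Ly)=s_L\phi(y)$ is a monotone map. By \eqref{eq:billey},
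$$(\widehat\phi^*\sigma_v)(s_Ly)=T_Lf(y),\qquad\omega_i(s_Ly)=T_L\omega_i(y)\quad(i\in I')\ ,$$
while $\omega_a(s_Ly)$ equals $\nu_a$ if $a\in L$ and $0$ otherwise.

Put $P_\mm=\int_wf\omega^\mm$, $\Omega_j=\sum_b\omega_{(j,b)}$ and $Z_j=\sum_b\nu_{(j,b)}$. Let $|\mm|+|\mathbf l|=\ell(\widehat w)-\ell(v)$. Apply the divided differences along $\ii$ to $\omega^\mm\Omega^{\mathbf l}\,\widehat\phi^*\sigma_v$. At $s_L$ the result is $P_\mm(\zeta+Z)Z^{\mathbf l}$ with $\nu_a=0$ for $a\notin L$. This polynomial is homogeneous of degree $nN$, so the remaining divided differences extract its coefficient of $\prod_a\nu_a$. Therefore
$$\int_{\widehat w}\omega^\mm\Omega^{\mathbf l}\,\widehat\phi^*\sigma_v=(N!)^n\,c(\mm,\NN-\mathbf l)\ ,$$
where the right side is zero unless $\mathbf l\le\NN$.

If $\ell(\widehat w)<\ell(v)$, then $G_N=0$. Otherwise $(N!)^nG_N$ is the polynomial of Lemma \ref{le:volume} for $\widehat\phi$, after the substitution $X_{(j,b)}=Y_j$. So $G_N$ is Lorentzian. Setting $X=0$ gives the last assertion of (a).
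\end{proof}

\begin{proof}[Proof of Theorem \ref{th:LR}]
Apply Theorem \ref{th:main} to the diagonal $[e,w]\to W\times W$, with $U=V$, and to the element $(u,v)$. In (b) we may assume $u\le w$, since otherwise both sides vanish.
\end{proof}

\section{Reflection subgroups and proof of Theorem \ref{th:t}(a)}\label{sect:t}

We realize the matrices $A(0),A(1),\ldots,A(n)$ inside one Coxeter group. Fix $n\ge0$. For $J\subset[n]$ let $A_J$ be the matrix with nodes $(i,a)$, where $i\in I$ and $a\in\{0\}\cup([n]\setminus J)$, and with the following $I\times I$ blocks. The block $(0,0)$ is $A(|J|)$. For $a\ne0$ the block $(a,a)$ is $A$, and the blocks $(0,a)$ and $(a,0)$ are $-Id$. All other blocks are zero. This is a real Cartan matrix; denote its group and root space by $W_J$ and $V_J$.

For $L\subset J$ put $g_i=\prod_{a\in J\setminus L}s_{i,a}\in W_L$. Define $\phi:W_J\to W_L$ and $\psi':V_J\to V_L$ by
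\begin{equation}\label{eq:absorb}
s_{i,0}\mapsto g_is_{i,0}g_i,\qquad\alpha_{i,0}\mapsto g_i\alpha_{i,0}=\alpha_{i,0}+\sum_{a\in J\setminus L}\alpha_{i,a}\ ,
\end{equation}
leaving the other generators and simple roots unchanged. The coroot of $g_is_{i,0}g_i$ is the analogous sum of simple coroots, and these roots and coroots pair according to $A_J$. Two reflections whose Cartan entries have product $4\cos^2(\pi/k)$, and vanish together, have a product of order $k$. So $\phi$ is a homomorphism and $\psi'$ is equivariant. By Example \ref{ex:maps}(b), $\phi$ is monotone on every lower interval. These maps are transitive in $L\subset J$. They are also compatible with the specialization $\alpha_{i,0}=\alpha_i$, $\alpha_{i,a}=0$ for $a\ne0$, which we denote by a bar.

Regard $\ii$ as a word in the nodes $(i,0)$. It is reduced in $W_J$, because the subgroup generated by these nodes maps onto $W$. Let $w_J$ be its product. For $z\in W_L$ and $J\supset L$ put
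$$F_z(J)=\overline{\int_{w_J}\phi^*\sigma_z}\in S\ .$$

The algebra \eqref{eq:BS} at $t=|J|$ is an algebra of functions on the subwords of $\ii$. The value of $\tau_k$ is $0$ if the $k$-th letter is absent, and otherwise it is the root $\beta$ of that letter in the subword, computed with $A(|J|)$. The integral extracts the coefficient of $\tau_{[m]}$. Applying \eqref{eq:billey} to the words produced by \eqref{eq:absorb}, we find:
\begin{itemize}
\item[(i)] If $z$ involves a node $(i,a)$ with $a\notin J\cup\{0\}$, then $F_z(J)=0$.
\item[(ii)] If $z$ involves only nodes $(i,0)$, then $\overline{\phi^*\sigma_z}=\sum_{\ii_E\in R(z)}\tau_E$. In particular, $F_z(J)$ is $1$ if $\ii\in R(z)$ and $0$ otherwise, independently of $J$.
\end{itemize}

\begin{lemma}\label{le:absorb}
For each $z\in W_L$ there are $M_{L'}\in\RR_{\ge0}[\alpha_i,i\in I]$, $L'\subset[n]$, such that $F_z(J)=\sum_{L'\subset J}M_{L'}$ for all $J\supset L$.
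\end{lemma}

\begin{proof}
We use descending induction on $L$. Let $L_1$ be the union of $L$ and the set of all $a\ne0$ such that $z$ involves a node $(i,a)$. If $L_1=L$, then (ii) applies.

Otherwise $F_z(J)=0$ unless $J\supset L_1$, by (i). By Theorem \ref{th:main}, the pullback of $\sigma_z$ to $W_{L_1}$ is a finite sum $\sum_{z'}b_{z'}\psi'(\sigma_{z'})$, where the $b_{z'}$ have nonnegative coefficients. So $F_z(J)=\sum_{z'}\overline{b_{z'}}F_{z'}(J)$ for $J\supset L_1$. Apply the inductive hypothesis to each $z'$, and replace each resulting index $L'$ with $L'\cup L_1$.
\end{proof}

Regard $u$ and $v$ as elements of $W_\emptyset$, using the nodes $(i,0)$. By (ii),
$$p_{u,v}^\ii(|J|)=\sum_{z\in W_\emptyset}\overline{p_{u,v}^z}\,F_z(J)\ .$$
By Theorem \ref{th:LR} and Lemma \ref{le:absorb}, this equals $\sum_{L\subset J}M_L$ for all $J\subset[n]$, where the $M_L$ have nonnegative coefficients. M\"obius inversion gives
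$$M_{[n]}=\sum_{k=0}^n(-1)^{n-k}\binom nk\,p_{u,v}^\ii(k)\ ,$$
which is the coefficient of $\binom tn$ in $p_{u,v}^\ii(t)$. This proves Theorem \ref{th:t}(a).\qed

\section{Examples}\label{sect:examples}

\subsection{Type $A_6$ and proof of Theorem \ref{th:t}(b)}
Take the reduced word $\ii=(2,3,1,2,3,4,5,6)$ and $u=v=s_3s_4s_5s_6$. Since $\ell(u)+\ell(v)=8$, we may set all $\alpha_i=0$. Put
$$q=1+t,\qquad\lambda=\tau_1+\tau_4,\qquad\omega=\tau_2+\tau_5,\qquad b=q(\tau_2+\tau_3)\ .$$
The relations \eqref{eq:BS} read
\begin{gather*}
\tau_1^2=0,\qquad\tau_2^2=q\tau_1\tau_2,\qquad\tau_3^2=q\tau_1\tau_3,\qquad\tau_4^2=(b-2\tau_1)\tau_4,\\
\tau_5^2=(q\lambda-2\tau_2)\tau_5,\qquad\tau_6^2=q\omega\tau_6,\qquad\tau_7^2=q\tau_6\tau_7,\qquad\tau_8^2=q\tau_7\tau_8\ .
\end{gather*}
We have $\tau_u=\omega\tau_6\tau_7\tau_8$, so $\tau_u^2=q^6\omega^5\tau_6\tau_7\tau_8$. If $\tau^2=c\tau$, then $(a+\tau)^k=a^k+\tau\sum_{i<k}a^i(a+c)^{k-1-i}$. Since $\tau_1^2=\tau_2^3=0$, this gives
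$$\omega^5=(q^4\lambda^4-3q^3\lambda^3\tau_2+4q^2\lambda^2\tau_2^2)\tau_5,\qquad\lambda^k=\big(b^{k-1}-(k-2)b^{k-2}\tau_1\big)\tau_4\quad(k\ge2)\ .$$
Hence $\lambda^4=(6q^4-4q^2)\tau_{[4]}$, $\lambda^3\tau_2=(3q^3-q)\tau_{[4]}$ and $\lambda^2\tau_2^2=q^2\tau_{[4]}$. Altogether,
$$p_{u,u}^\ii(t)=q^{10}(q^2-1)(6q^2-7)=-2t+O(t^2)\ .$$
This proves Theorem \ref{th:t}(b). The polynomial even takes negative values, for $0<t<\sqrt{7/6}-1$. In agreement with Theorem \ref{th:t}(a), it is nonnegative at every nonnegative integer.

\subsection{A noncrystallographic folding}
Let $W'$ be dihedral of order $10$, with $a_{12}=a_{21}=-g$, where $g=2\cos(\pi/5)$, and with simple roots $\zeta_1,\zeta_2$. Let $W$ be of type $A_4$. The formulas
$$\phi(s_1')=s_1s_3,\quad\phi(s_2')=s_2s_4,\qquad\psi(\alpha_1,\alpha_2,\alpha_3,\alpha_4)=(\zeta_1,\,g\zeta_2,\,g\zeta_1,\,\zeta_2)$$
define a folding, because $g^2=g+1$. By \eqref{eq:billey},
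$$\phi^*\sigma_{s_1s_3}=g\,\omega_1^2=g\zeta_1\,\sigma_{s_1'}+g^2\,\sigma_{s_2's_1'}\ .$$
The branching coefficients are positive, as Theorem \ref{th:main} requires. They are irrational, so this pullback is not induced by a map of varieties.

\end{document}
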